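# The Hasse principle and weak approximation for cubic hypersurfaces over global function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over every global function field, smooth cubic hypersurfaces satisfy the Hasse principle in dimension at least 3 and weak approximation in dimension at least 5. We deduce this from the existence, over any perfect constant field, of a geometrically irreducible family of sections with prescribed jets.

## 1. Introduction

Tian [T1] proved weak approximation for smooth cubic hypersurfaces of dimension at least 2 over the function field of a complex curve. We treat constant fields that are not algebraically closed, in every characteristic.

Call a point $x$ of a cubic $X$ *hyperbolic* if some line through $x$, defined over the same field, lies in $X$ or meets $X$ at $x$ with multiplicity 3.

**Theorem A.** Let $K$ be a global function field. Let $X\subset\mathbb P^{n+1}_K$ be a smooth cubic hypersurface, $n\ge3$, with $X(K_v)\neq\emptyset$ for all places $v$.

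1. $X(K)\ne\emptyset$.
2. If $n\ge5$, then $X(K)$ is dense in $\prod_vX(K_v)$.
3. For every $n\ge3$, hyperbolic points $x_v\in X(K_v)$ at finitely many places can be simultaneously approximated by points of $X(K)$.

**Theorem B.** Let $B$ be a smooth projective geometrically connected curve over a perfect field $k_0$. Let $X$ be a smooth cubic hypersurface of dimension $n\ge3$ over $k_0(B)$ with points in all completions, and let $\mathcal X\subset\mathbb P^{n+1}\times B$ be its closure. Fix local points $x_v$ at finitely many places and an integer $N_0\geq 1$. Then the scheme of sections of $\mathcal X\to B$ congruent to each $x_v$ modulo $\mathfrak m_v^{N_0}$ contains a geometrically irreducible $k_0$-subvariety.

In particular, $X$ satisfies weak approximation if $k_0$ is pseudo-algebraically closed. The first step towards Theorem B contains the theorem of [T1].

**Theorem C.** A smooth projective separably rationally connected (SRC) variety over the function field of a curve over an algebraically closed field satisfies weak approximation at all places.

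### Previous results and what is new

Apart from special families such as diagonal forms, the best results I know over global function fields of characteristic $p$ are these.

| Property | Known range | Here |
|---|---|---|
| Hasse principle | $n\ge4$, $p\ge7$ (Tian [T2]) | $n\ge3$, all $p$ |
| Weak approximation | $n\ge10$, $p\ge7$ (Tian–Zhang [TZ]) | $n\ge5$, all $p$ |
| Both, over $\mathbb F_q(t)$ | $n\ge6$, $p\ge5$ (Browning–Vishe [BV]) | as above |

Theorems A and B are the new results. In particular they cover cubic threefolds, the lowest dimension in which the Brauer group gives no obstruction. I do not prove full weak approximation over global function fields for $n=3,4$.

The preprint [P1], whose text I have not seen, concerns the integral Tate conjecture and a local-global principle. The known consequence of that conjecture is a local-global principle for zero-cycles. Passing from zero-cycles of degree one to points is the Cassels–Swinnerton-Dyer conjecture. It is now proved for surfaces [P2] but, to my knowledge, not in higher dimension.

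I claim no priority for the statement of Theorem C. Hassett and Tschinkel [HT] conjectured it in characteristic zero and proved it at places of good reduction. Tian [T2] proved it for cubics when $p\ge7$. Over $\mathbb C$ it follows from recent analytic work of Du–Guo–Xie [DGX] and Wu [W], who also reports a preprint of Liu. Work of Starr and Tian on the SRC case is announced in [CT, Remark 2.3]. We give a short algebraic proof, because Theorem B rests on a one-parameter version of it.

Several ideas come from earlier work:

- degenerating multisections [GHS, dJS];
- globalizing local deformations by attaching rational curves [RS], done here by patching in the style of [HH];
- Galois-invariant combs, and the use of simple connectedness to obtain irreducible fibres [K99, KS, KT];
- combining the Lang–Weil estimates with secant lines [T2, TZ].

### Standard facts

We use the following from [K96, II.1, II.3, IV.3]. Over an algebraically closed field, any finite subset of a smooth projective SRC variety lies on a very free rational curve. Being SRC is open in smooth projective families. Restriction of maps $\phi$ from $\mathbb P^1$ to a finite subscheme $D$ is smooth where $H^1(\phi^*T(-D))=0$, also in families.

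## 2. A patching lemma

In §§2, 3 and 5, $k$ is algebraically closed and $K=k(B)$. At a point $b\in B$, the letter $t$ denotes a uniformizer in $K$, so $K_b=k((t))$.

Let $A$ be a $k$-algebra, and let $f,g$ be points of projective space with values in an $A[[t]]$-algebra. We write **$f\equiv_N g$ over $A$** if $g=\gamma f$ for a matrix $\gamma$ over $A[[t]]$ with $\gamma\equiv1 \bmod t^N$. This is an equivalence relation. It holds if the coordinates of $f$ and $g$ in an affine chart defined over $k$ differ by elements of $t^NA[[t]]$.

Let $R=\kappa[[s_1,\dots,s_r]]$, where $\kappa$ is a finitely generated $k$-algebra, and let $\mathfrak m=(s_1,\dots,s_r)$. A *denominator* is an element of $t^a+\mathfrak mR[[t]]$ for some $a\ge0$. Put

$$R_b=R[[t]][\text{denominators}^{-1}]\ \subset\ \hat R_b=\kappa((t))[[s_1,\dots,s_r]],$$

$$R_K=(R\otimes K)[(1+\mathfrak m\otimes K)^{-1}]\ \subset\ \hat R_K=(\kappa\otimes K)[[s_1,\dots,s_r]].$$

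Then $R_K\subset R_b$, and $\mathfrak m$ lies in the Jacobson radical of all four rings. By Weierstrass preparation, a denominator is a unit times a monic polynomial in $t^a+\mathfrak m[t]$. Hence a $k$-homomorphism from $R$ to a field $E$ induces maps $R_b\to E((t))$ and $R_K\to E(B)$. Preparation also gives:

**(2.1)** *If $z\in\hat R_K$ lies in $R_b$ for all $b$, and in $R[[t]]$ for almost all $b$, then $z\in R_K$.*

Indeed, multiply $z$ by the finitely many Weierstrass polynomials of its denominators, which are units of $R_K$. All coefficients of the product lie in $\kappa\otimes H^0(B,D)$ for one divisor $D$. So the product lies in $R\otimes H^0(B,D)$.

**Lemma 1.** Let $Y$ be smooth and projective over $K[\lambda]_{(\lambda)}$, with SRC closed fibre $Y_0$. Map $\lambda$ to an element of $\mathfrak m$. Let $\sigma\in Y_0(K)$, and suppose that for every $b\in B$ we are given a lift $f_b\in Y(R_b)$ of $\sigma$. Fix a finite set $\Sigma\subset B$, an integer $N\geq1$, and a finite list $z$ of functions on $Y$ regular at $\sigma$.

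Then $\sigma$ has a lift $g\in Y(R_K)$ such that $z(g)-z(f_v)$ has entries in $t^NR[[t]]$ for all $v\in\Sigma$.

Moreover, let $\bar R$ be obtained from $R$ by dividing $\kappa$ by an ideal or by killing a variable. If all $f_b$ map to one point $\bar g\in Y(\bar R_K)$, we can arrange that $g$ maps to $\bar g$.

*Proof.* Choose an affine neighbourhood of $\sigma$ with étale coordinates $y=(y_1,\dots,y_n)$ vanishing at $\sigma$. After enlarging the list $z$, this neighbourhood is given by equations $G(y,z)=0$ with $\partial G/\partial z$ square and invertible. Lifts of $\sigma$ to $\hat R_K$ or $\hat R_b$ correspond bijectively to vectors $y\equiv0\bmod\mathfrak m$.

Choose a finite set $S\supset\Sigma$ such that for $b\notin S$ the following hold: $Y$ extends to a smooth projective scheme over $k[[t,\lambda]]$ with SRC closed fibre; the étale chart and its point $\sigma$ extend; and $y(\bar g)$ has entries in $\bar R[[t]]$. For each $b$ we describe vectors $y$ whose lifts lie in $Y(R_b)$, together with a lattice $M_b\subset K_b^n$.

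*(i) Places $b\notin S$.* By Hensel's lemma, every $y\in\mathfrak mR[[t]]^n$ gives $z$ with entries in $R[[t]]$. Put $M_b=k[[t]]^n$.

*(ii) Places $b\in S$.* Multiply $G$ by the inverse of $\partial G/\partial z$ at $f_b$, expand around $f_b$, and let $d$ be a common denominator of the coefficients. Substitute
$$y=y(f_b)+d^2t^Ne,\qquad z=z(f_b)+dt^Ne'$$
and divide by $dt^N$. The equations become
$$e'+(\text{linear in }e)+(\text{terms of degree}\ge2\text{ in }e,e')=0,$$
with coefficients in $R[[t]]$. For every $e\in\mathfrak mR[[t]]^n$ they have a solution $e'$ with entries in $\mathfrak mR[[t]]$. If $d^2t^N\equiv t^{a_b}\bmod\mathfrak m$, put $M_b=t^{a_b}k[[t]]^n$.

*(iii) An alternative at places $b\notin S$.* Take a very free curve in the fibre, sending $0$ to $\sigma(b)$ with derivative $\xi\in k^n$. The possible $\xi$ are dense in $k^n$. Evaluation at $0$ is smooth, so the curve extends to a family of maps from $\mathbb P^1$ over $k[[t,\lambda,w_1,\dots,w_n]]$ whose value at $0$ has coordinates $w$. For $w\in\mathfrak mR[[t]]^n$ and $u\in\mathfrak m$, evaluation at $u/t$ gives a point of $Y(R_b)$ with
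$$y=w+\sum_{i\ge1}\xi_i(t,\lambda,w)(u/t)^i,\qquad \xi_1(0,0,0)=\xi .$$
Put $M_b=k[[t]]^n+k\,\xi/t$.

If we use only (i) and (ii), the quotient of the adelic vectors by $K^n+\prod M_b$ is $H^1(B,\mathcal O(-\sum a_bb))^n$. By Serre duality, a nonzero functional on it is a vector of rational differentials. Such a vector pairs nontrivially with $\xi/t$ for general $b$ and $\xi$. So the quotient becomes zero once we use (iii) at finitely many suitable places.

We now find $y\in\mathfrak m\hat R_K^n$ having the prescribed form at every $b$, by induction on the degree in the $s_i$. Let $R_j$ be the degree $j$ part of $R$. Changing the local parameters at $b$ in degree $j$ changes the local vector, modulo $\mathfrak m^{j+1}$, by an arbitrary element of the $t$-adic completion of $R_j\otimes M_b$. The quotient above remains zero after tensoring with $R_j$. So the discrepancies in degree $j$ can be removed by changing $y$ and the local parameters in degree $j$. The limit defines $g\in Y(\hat R_K)$. By (2.1) it lies in $Y(R_K)$, and (ii) gives the congruences.

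For the last assertion, start the induction with a coefficientwise lift $y$ of $y(\bar g)$ that is regular outside $S$, and with $e=0$, $u=0$, $w=y$. All discrepancies then have coefficients in $\ker(R_j\to\bar R_j)$. Choose all corrections with coefficients in this subspace. ∎

For a constant family $Y=X\subset\mathbb P^r_K$, the conclusion gives $g\equiv_Nf_v$ over $R$.

## 3. Proof of Theorem C

Let $X\subset\mathbb P^r_K$ be smooth, projective and SRC, with closure $\mathcal X\subset\mathbb P^r\times B$. Fix a finite nonempty set $\Sigma\subset B$, points $x_v\in X(K_v)$ for $v\in\Sigma$, and $N_0\geq1$. A section, over any extension of $k$, is *admissible* if it is congruent to each $x_v$ modulo $t^{N_0}$. Admissible sections form a scheme locally of finite type over $k$. We must show that it is nonempty.

### A pencil of étale algebras

**(3.1)** *Let $W$ be a smooth $K$-variety and $\Omega_v\subset W(K_v)$ nonempty open sets, $v\in\Sigma$. There are a monic separable $P\in K[Z]$, a point $w\in W(K[Z]/P)$, and roots $r_v\in k[[t]]\subset K_v$ of $P$ with $w(r_v)\in\Omega_v$.*

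Indeed, an étale chart is open on $K_v$-points, so some point of $\Omega_v$ lies over a $K$-point of affine space. Its field of definition is finite and separable over $K$. Take the product of these fields over $v$, choose a generator, and rescale it.

**Lemma 2.** Let $P$ and $r_v$ be as above, and let $M\geq1$. For almost every point $\infty\in B$ there is a monic $P_\lambda\in K(\lambda)[Z]$, regular at $\lambda=0$ and $\lambda=1$, with $P_0=P$ and the following properties.

(a) For $R=k[[\lambda]]$ and $b\ne\infty$, there is an isomorphism $R_b[Z]/P_\lambda\cong R_b[Z]/P$ lifting the identity.

(b) For $v\in\Sigma$, the root $\rho_v$ of $P_\lambda$ corresponding to $r_v$ lies in $r_v+t^Mk[\lambda][[t]]$.

(c) $P_1$ has a simple root $a\in K$, and $\rho_v|_{\lambda=1}=a$ for all $v\in\Sigma$.

*Proof.* Choose a monic $Q=(Z-a)Q_1\in K[Z]$ with $a$ very close to $r_v$ and $Q_1$ very close to $P/(Z-r_v)$, for all $v\in\Sigma$. Let $\Sigma'$ consist of the other places where $P$ or $Q$ is not integral or the discriminant of $P$ is not a unit. For $\infty\notin\Sigma\cup\Sigma'$, choose $h\in K$ regular outside $\infty$, with value $1$ on $\Sigma$ and vanishing to high order on $\Sigma'$. Put
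$$P_\lambda=P+\frac{\lambda h}{1-\lambda+\lambda h}\,(Q-P).$$

At $b\in\Sigma\cup\Sigma'$, the polynomial $P_\lambda$ is $t$-adically very close to $P$ over $k[[\lambda]]((t))$. Newton's method gives a root of $P_\lambda$ in $k[[\lambda]]((t))[Z]/P$ that is close to $Z$ and equals $Z$ modulo $\lambda$. At the other $b\neq\infty$, the $\lambda$-adic Hensel lemma gives a root lifting $Z$. Nakayama's lemma now gives (a).

At $v\in\Sigma$ the closeness holds over $k[\lambda]((t))$, which gives (b). Uniqueness of the root near $r_v$ gives (c). ∎

We shall apply Lemma 1 to the Weil restriction
$$Y(A)=X(A[Z]/P_\lambda).\tag{3.2}$$
It is smooth and projective over $K[\lambda]_{(\lambda)}$, and $Y_0$ is geometrically a power of $X$. Take for $z$ the coefficients of the affine coordinates in the basis $1,Z,Z^2,\dots$. The conclusion of Lemma 1 then gives $g(\rho_v)\equiv_Nf_v(\rho_v)$ over $R$.

### Germs

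Let $\mathcal O=k'[[s]]$ with $k'\supset k$ algebraically closed. Form $\mathcal O_v$ and $\mathcal O_K$ over the ground field $k'$. They are the localizations of $\mathcal O[[t]]$ and $\mathcal O\otimes_kK$ at $(s)$, and they are discrete valuation rings.

A *germ* over $\mathcal O$ is a point $\sigma\in X(k'(B))$ with lifts $f_v\in X(\mathcal O_v)$, $v\in\Sigma$, such that $f_v\equiv_{N_0}x_v$ over $k'((s))$. The point $\sigma$ itself need not be admissible.

For $N\ge N_0$, an *$N$-approximant* is a lift $G\in X(\mathcal O_K)$ of $\sigma$ with $G\equiv_Nf_v$ over $\mathcal O$ for all $v\in\Sigma$. It is an admissible section over $k'((s))$. Approximants exist by Lemma 1, applied with $f_b=\sigma$ for $b\notin\Sigma$. So it suffices to construct one germ.

**(3.3) Germs from multisections.** Suppose $k[\lambda]\subset\mathcal O$ with $\lambda\equiv1\bmod s$. Let $\alpha\in k'(B)[[s]]$ be the root of $P_\lambda$ lifting $a$. By Lemma 2(b),(c), its expansion at each $v\in\Sigma$ is $\rho_v\in\mathcal O[[t]]$. Thus the field $k'((s))(B)(\alpha)$ embeds in $k'(B)((s))$ and in $\operatorname{Frac}\mathcal O_v$, compatibly with their inclusions in $k'((t))((s))$.

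Let $g$ be a point of $X$ over this field. By properness, $g(\alpha)$ has a reduction $\sigma\in X(k'(B))$, and $f_v=g(\rho_v)\in X(\mathcal O_v)$ lifts $\sigma$. These form a germ if every $g(\rho_v)$ satisfies the required congruence.

Put $\Lambda=\overline{k(\lambda)}$ and fix a valuation of $\Lambda$ above $\lambda=1$. Every finite subextension has completion $k((s))$. By (3.3), all $\rho_v$ are roots of one irreducible factor of $P_\lambda$ over $\Lambda(B)$. Let $C\to B_\Lambda$ be the corresponding smooth projective curve. The root $\rho_v$ gives a point $c_v\in C$, étale over $v$.

Call a $B$-morphism $C\to\mathcal X$ an *admissible section on $C$* if it is congruent to $x_v$ modulo $t^{N_0}$ at each $c_v$. Such a section over $\Lambda$ is defined over a finite extension of $k(\lambda)$, so it determines a germ.

*Proof of Theorem C.* Apply (3.1) to $W=X$, with $w(r_v)\equiv_{N_0}x_v$. Apply Lemma 2 with $\infty$ chosen so that $\mathcal X$ has a smooth SRC fibre there and the roots $r_1,\dots,r_d\in k[[t]]$ of $P$ at $\infty$ are distinct modulo $t$.

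We lift $w\in Y_0(K)$ locally over $R=k[[\lambda]]$. For $b\ne\infty$, take the constant lift given by Lemma 2(a).

At $\infty$, choose a very free curve through the reductions of the points $w(r_i)$. Precompose it with a self-map of $\mathbb P^1$ of large degree, so that these values are taken at the $r_i \bmod t$ and the relevant $H^1$ vanishes. It then lifts to $\phi:\mathbb P^1_{k[[t]]}\to\mathcal X$ with $\phi(r_i)=w(r_i)$. Take $f_\infty=\phi(Z)$.

Lemma 1 gives $g\in Y(R_K)$ with $g(\rho_v)\equiv_{N_0}x_v$. Hence the $\Lambda$-scheme of admissible sections on $C$ is nonempty, and so has a $\Lambda$-point. This point gives a germ, whose approximants are admissible sections on $B$. ∎

## 4. Parametrizing cubics

From now on $X=\{F=0\}$ is a smooth cubic of dimension $n\ge3$. We use the following facts, valid in every characteristic.

- $X$ is geometrically simply connected, by Grothendieck's Lefschetz theorem.
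- The Gauss map is a morphism given by quadrics, so it is finite. Thus hyperplane sections have finitely many singular points and are integral.
- The scheme of lines is smooth and geometrically connected of dimension $2n-4$ [AK]. Every geometric point lies on a line.
- If $X$ has a rational point, it is unirational [K02].

For distinct $x,y\in X$ whose line is not in $X$, let $x\circ y$ be the third intersection point. Call $(x,y)$ *transverse* if the three points are distinct. This means that $\nabla F(x)\cdot y\neq0$ and $\nabla F(y)\cdot x\ne0$.

For every $x$, a general $y$ is transverse to $x$. Otherwise, taking $x=(1:0:\dots:0)$, we would have $\partial_0F=0$. Smoothness at $x$ then forces characteristic 2. The other $n+1$ partials have a common zero, which is a singular point of $X$ by Euler's formula.

**Lemma 3.** Suppose the ground field $K$ is infinite and $X(K)\ne\emptyset$. There are nonempty open subsets $V_1,V$ of affine spaces over $K$, an étale map $\psi_1:V_1\to X$, and a smooth map $\psi_0:V\to X$ whose nonempty fibres are geometrically irreducible.

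Applied over $\bar K$, this also shows that $X$ is SRC.

*Proof.* For general $p$, the section $X_p=X\cap T_pX$ is not a cone with vertex $p$. Otherwise the lines would form a family of dimension $2n-3$. So projection from $p$ makes $X_p$ rational.

We claim that $\circ:X_p\times X_{p'}\dashrightarrow X$ is generically smooth for general $p,p'$. The variety of pairs $(p,x)$ with $x\in X_p$ is irreducible, so one example suffices. Fix $p$, a smooth point $x\in X_p$, and a point $y$ transverse to $x$. Projection from the line $xy$ identifies the tangent spaces of $X$ at $x$, $y$ and $x\circ y$. Under these identifications, both partial differentials of $\circ$ are nonzero scalars.

Thus, among the $p'$ with $y\in X_{p'}$, smoothness at $(x,y)$ can fail only when $T_{p'}X$ belongs to one fixed pencil of hyperplanes. These $p'$ form a set of dimension $n-1\ge2$, and the Gauss map is finite. This proves the claim.

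By [K02] we can take $p,p'\in X(K)$. Restricting the resulting parametrization to a general affine subspace gives $\psi_1$.

Put $\psi_0(u,u')=\psi_1(u)\circ\psi_1(u')$ on the transverse locus. This map is smooth. Let $x$ be a geometric generic point of $X$, and let $\iota$ be the birational involution $y\mapsto x\circ y$. Let $E$ be the Galois closure of the geometric function field extension given by $\psi_1$. The fibre of $\psi_0$ over $x$ is irreducible if $E\cap\iota^*E$ is the trivial extension.

Let $D\subset X_{\bar K}$ be the branch divisor of $E$. At every $y\in D(\bar K)$, the map $\iota$ is a local isomorphism, and $x\circ y$ is a generic point of $X$, so it is not in $D$. Hence $\iota^*E$ is unramified along every component of $D$. The intersection is therefore unramified in codimension one. It is trivial by purity and simple connectedness. Shrinking $V$ finishes the proof. ∎

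## 5. Connecting sections

Keep the notation of §3, with $X$ a cubic. An *admissible family* over a scheme $T$ is a $B$-morphism to $\mathcal X$ from an open neighbourhood of $\Sigma\times T$ in $B\times T$, having the prescribed jets. Its members extend to admissible sections, whose degrees may vary.

Let *linkage* be the equivalence relation on admissible sections over $k$ generated by admissible families over smooth connected curves. Linkage classes are unions of connected components of the scheme of admissible sections. So an admissible section $\sigma$ over any extension field has a class $[\sigma]$. The same definitions apply to $(C,c_v)$ over $\Lambda$.

**(5.1)** *All members of an admissible family over a domain $A$ have the same class.*

Indeed, we may assume $A$ finitely generated. Any two closed points lie on an irreducible curve. On a dense open subset of any subvariety, the family gives a morphism to the scheme of sections.

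**(5.2)** *Let $A$ be a noetherian domain. A section $g$ over $\operatorname{Frac}A$ with $g\equiv_{N_0}x_v$ over $A$ for all $v\in\Sigma$ is an admissible family over $A$.*

Indeed, its affine coordinates lie in $A[[t]]$. They are therefore regular near $v\times\operatorname{Spec}A$, by faithful flatness of completion.

**Lemma 4.** For a given germ and all large $N$, all $N$-approximants have the same class.

We call this the *class of the germ*. It is unchanged by extension of $\mathcal O$, since approximants remain approximants.

*Proof.* Let $G,G'$ be $N$-approximants of $(\sigma,f_v)$. Work over $k'$ and put $R=k'[\tau][[s]]$. At every $b$ we construct a lift $f'_b\in X(R_b)$ of $\sigma$ that equals $G$ at $\tau=0$ and $G'$ at $\tau=1$.

Choose $c\in X(k'(B))$ transverse to $\sigma$, and put $c'=c\circ\sigma$. The rational map
$$m(x,y)=(c\circ x)\circ(c'\circ y)$$
is regular at $(\sigma,\sigma)$ and satisfies $m(x,\sigma)=x=m(\sigma,x)$. For $b\notin\Sigma$, put
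$$f_b'=m\big(G((1-\tau)s),\,G'(\tau s)\big).$$

For $v\in\Sigma$, scale $F$ to be integral, and represent $f_v$ by a vector $\mathbf f$ over $k'[[s,t]]$ without common factor. This vector is unimodular after inverting $t$. As $X$ is smooth, there are $j\geq0$ and a vector $\mathbf e$ over $k'[[s,t]]$ with $\nabla F(\mathbf f)\cdot\mathbf e=t^j$. In particular $t^j$ lies in the ideal generated by the entries of $\mathbf f$. Assume $N\ge N_0+2j$.

Write $G=\gamma f_v$ and $G'=\gamma'f_v$ with $\gamma,\gamma'\equiv1\bmod t^N$, and put
$$\mathbf p=(1-\tau)\gamma\mathbf f+\tau\gamma'\mathbf f.$$
Modulo $s$, this is a unit multiple of $\mathbf f$. So $F(\mathbf p)$ is divisible by $t^N$ and vanishes for $s=0$, for $\tau=0$ and for $\tau=1$. Newton's method gives $\epsilon\in t^{-j}F(\mathbf p)R[[t]]$ with $F(\mathbf p+\epsilon\mathbf e)=0$.

Let $f'_v$ be the point represented by $\mathbf p+\epsilon\mathbf e$. This vector is congruent to $\mathbf f$ modulo $t^{N-j}$, so $f_v'\equiv_{N-2j}f_v$ over $R$.

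Lemma 1 gives $G''\in X(R_K)$ restricting to $G$ and $G'$, with $G''\equiv_{N_0}f_v$ over $R$. By (5.2) it is an admissible family over $R[1/s]$. Apply (5.1). ∎

**Lemma 5.** Linked admissible sections on $C$ determine germs of the same class.

*Proof.* Consider an admissible family $g$ on $C$ over a smooth connected affine $\Lambda$-curve $T$, and two points of $T(\Lambda)$. Descend these data to a finite extension $k(\Gamma)$ of $k(\lambda)$, where $\Gamma$ is a smooth projective curve. Let $o\in\Gamma$ be the chosen point over $\lambda=1$. Choose a smooth projective surface $\mathcal T\to\Gamma$ whose generic fibre contains $T$ as a dense open subset. The fibre $\mathcal T_o$ is connected, by Zariski's connectedness theorem.

The root of $P_\lambda$ near $a$ defines an étale neighbourhood of $(\mathcal T_o)_K$ in $\mathcal T_K$. We view $g$ as a rational map from this smooth $K$-surface to $X$. It has finitely many base points, including infinitely near ones. So, after blowing up $k$-points over $o$, we may assume that $g$ is regular at every constant point $\mu\in\mathcal T_o(k)$. We may also assume that the reduced components of $\mathcal T_o$ are smooth.

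A *test* is a map $\operatorname{Spec}k'[[s]]\to\mathcal T$ sending the closed point into $\mathcal T_o$ and the generic point into $T$. By (3.3), a test gives a germ and hence a class. The two given points of $T$ are tests centred at closed points, and every closed point of $\mathcal T_o$ is the centre of a test. By connectedness, it suffices to compare tests centred at closed points $\mu,\mu'$, possibly equal, of one component $D$.

Choose rational functions $s_1,s_2$ that are local coordinates at both points, with $D=\{s_1=0\}$ there. Then $\hat{\mathcal O}_{\mathcal T,D}=k(D)[[s_1]]$, with coefficient field containing $s_2$. Extending the coefficient field to an algebraically closed field gives a test. Any two such extensions have a common extension, so the class $[D]$ of this test does not depend on the extension. We show that every test centred at $\mu$ has class $[D]$. The same argument applies at $\mu'$.

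Put $R=\hat{\mathcal O}_{\mathcal T,\mu}=k[[s_1,s_2]]$ and $\bar R=R/(s_1)$. Since $g$ is regular at $\mu$, the substitution $Z=\rho_v$ gives $f_v\in X(R_v)$ lifting $g(\mu)\in X(K)$. Modulo $s_1$, all the $f_v$ equal the restriction $\bar g\in X(\bar R_K)$ of $g$ to $D_K$. For $b\notin\Sigma$, put $f_b=\bar g$, using $k[[s_2]]\subset R$. For each $N\ge N_0$, Lemma 1 gives $G_N\in X(R_K)$ with
$$G_N\equiv_Nf_v\text{ over }R,\qquad G_N\bmod s_1=\bar g .$$

The pullback of $G_N$ is an $N$-approximant for every test centred at $\mu$. By the second condition, it is also one for the test $R\to\overline{k((s_2))}[[s_1]]$, whose class is $[D]$. Finally, by (5.2), $G_N$ is an admissible family over the integral affine scheme $\operatorname{Spec}R\times_{\mathcal T}T$. The generic points of all these tests map to that scheme. Take $N$ large and apply (5.1). ∎

**Proposition 6.** Let $V\subset\mathbb A^m_K$ be open, and let $\psi:V\to X$ be smooth with geometrically irreducible nonempty fibres. Assume for every $v\in\Sigma$:

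$(*)$ the tautological point $u\in\mathbb A^m(k[u]((t)))$ lies in $V$, and $\psi(u)\equiv_{N_0}x_v$ over $k[u]$.

Then every $\sigma\in X(K)$ that lies in $\psi(k[[t]]^m)$ at every $v\in\Sigma$ is linked to $\psi(0)$.

*Proof.* Apply (3.1) to $W=\psi^{-1}(\sigma)$, with $w(r_v)\in k[[t]]^m$. Represent $w$ by a vector $w(Z)$ of polynomials of degree less than $d=\deg P$. Apply Lemma 2 with $M$ so large that $w(\rho_v)\in k[\lambda][[t]]^m$.

Choose $\infty$ general. Then the roots $r_1,\dots,r_d$ of $P$ at $\infty$ are integral and distinct modulo $t$. Also, $W$ has a smooth model $\mathcal W$ at $\infty$ with irreducible special fibre, and $w_i=w(r_i)\in\mathcal W(k[[t]])$.

Put $g=\psi(w(Z))$. This is a point of the scheme $Y$ of (3.2), and it lifts $\sigma$. It gives an admissible section on $C$, which the family $\psi(\tau w(Z))$ links to $\psi(0)$. We claim that $g$ is also linked on $C$ to $\sigma$.

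Since $\mathcal W_\infty^d$ is irreducible, any two of its points are joined by an irreducible curve. Lifting by smoothness, we find a smooth connected affine curve $\operatorname{Spec}\kappa$, distinct points $\tau_0,\tau_1$ on it, and $\tilde w_i\in\mathcal W(\kappa[[t]])$ with
$$\tilde w_i(\tau_0)=w_i,\qquad\tilde w_i(\tau_1)=w_1 .$$
Choose $\beta\in\kappa$ with $\beta(\tau_0)=1$ and $\beta(\tau_1)=0$. Over $R=\kappa[[\lambda]]$ we construct local lifts $f_b\in Y(R_b)$ of $\sigma$ that equal $g$ at $\tau_0$ and $\sigma$ at $\tau_1$.

At $\infty$, let $e_i(Z)$ be the Lagrange polynomials of the $r_i$, and put
$$f_\infty=\psi\Big(\sum_i\tilde w_i\,e_i(Z)\Big).$$
Modulo $\lambda$, the argument is the tuple $(\tilde w_i)$ of points of $W$. So $f_\infty$ is defined and lifts $\sigma$. At $\tau_0$ the argument is $w(Z)$, and at $\tau_1$ it is $w_1$.

At $b\ne\infty$, Lemma 2(a) identifies $g$ with a point $g_b(\lambda)$ of the constant family $Y_0$. Put $f_b=g_b(\beta\lambda)$. For $v\in\Sigma$, condition $(*)$ gives
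$$f_v(\rho_v)=\psi\big(w(\rho_v(\beta\lambda))\big)\equiv_{N_0}x_v\quad\text{over }R.$$

Lemma 1 gives a point of $Y(R_K)$ that has these jets and restricts to $g$ and $\sigma$. Let $k((s))$ be a finite extension of $k((\lambda))$ over which $C$ and the $c_v$ are defined. By (5.2), our point is an admissible family on $C$ over $\kappa((s))$. This ring is geometrically integral over $k((s))$. Extending scalars to $\overline{k((s))}\supset\Lambda$ and applying (5.1) proves the claim.

By Lemma 5, the germs of $\sigma$ and $\psi(0)$ have the same class. These germs are constant, so each section is its own approximant. Hence $[\sigma]=[\psi(0)]$. ∎

## 6. Proof of Theorem B

Put $K_0=k_0(B)$, $k=\bar k_0$ and $K=k(B)$.

### Set-up

**Lemma 7.** There is a connected component $\mathcal F$ of the $K_0$-scheme of very free maps $\mathbb P^1\to X$ such that evaluation at $0$ is smooth and surjective, with geometrically irreducible generic fibre.

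*Proof.* Choose a finite union $H$ of components on which evaluation is surjective. Let $\bar\eta$ be a geometric generic point of $X$. Consider combs whose handle is a parametrized $\mathbb P^1$ mapping constantly to $\bar\eta$, with one tooth from each irreducible component of $H_{\bar\eta}$, attached at distinct nonzero points.

These combs form an irreducible Galois-invariant family of smooth points in the space of parametrized stable maps with $0\mapsto\bar\eta$. The component containing them is therefore geometrically irreducible over $K_0(X)$. Its general member is very free, and this defines $\mathcal F$.

Given $y\in X(\bar K_0)$, a member of $H$ through $y$ deforms to one through $y$ and $\bar\eta$. So some comb has a tooth through $y$. Since the teeth are very free, that comb smooths to a very free curve through $y$. Reparametrizing shows that $y$ is in the image of $\mathcal F$. ∎

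Enlarge the set $\Sigma$ of prescribed places, choosing local points at the new ones. We arrange that $\Sigma\neq\emptyset$, that $\mathcal X$ is smooth over $U=B\setminus\Sigma$, and that $\mathcal F$ spreads out over $U$ with the same properties.

Increase $N_0$ beyond the valuation of $\nabla F(x_v)$ for each $v$. In affine coordinates centred at $x_v$, substitute $z=t^{N_0}z'$ and remove the common power of $t$ from the equation. The new special fibre is an affine hyperplane. These dilatations give a smooth model $\mathcal X'\to B$ over $k_0$, whose sections are the admissible sections.

Now extend scalars to $k$. A *stable section* is a stable map to $\mathcal X'$ consisting of a section, called the *handle*, and vertical trees of rational curves. The trees lie over $U$, because the other fibres are affine. Let $\mathcal M$ be the stack of stable sections; see [AO] for stable maps in arbitrary characteristic. Write $f\sim f'$ if $f$ and $f'$ lie in the same connected component of $\mathcal M$.

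Let $\mathcal I\to\mathcal X_U$ parametrize a point together with a vertical line through it. The variety $\mathcal I$ is irreducible, and the map is proper and surjective.

**(6.1)** *For every connected $T\to\mathcal X_U$ of finite type, each connected component of $T\times_{\mathcal X_U}\mathcal I$ surjects onto $T$.*

Indeed, the finite part of the Stein factorization is a dominant map from an integral scheme to a normal one. It is therefore universally open as well as closed.

### Step 1. A section linked to its conjugates

*There is an admissible section $\sigma$ over $k$ that is linked to all its Galois conjugates and for which $\sigma^*\mathcal I=U\times_{\mathcal X_U}\mathcal I$ is connected.*

By Theorem C, $X(K)\ne\emptyset$. Take $\psi_0:V\to X$ from Lemma 3, with $V\subset\mathbb A^m$. Translate so that $0\in V$ and $\psi_0(0)$ is transverse to every $x_v$. Put $y_v=\psi_0(0)\circ x_v$. The map $(y,u)\mapsto y\circ\psi_0(u)$ is regular at $(y_v,0)$, with value $x_v$.

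Rescale $u$ by a function vanishing to high order on $\Sigma$. Then $\psi(u)=y\circ\psi_0(u)$, restricted to the transverse locus, satisfies $(*)$ whenever $y$ is close enough to every $y_v$. By Theorem C, choose such a $y\in X(K)$, close enough that also $y\circ x_v$ lies in the open set $\psi_0(k[[t]]^m)$.

Now $\psi(k[[t]]^m)$ is an open neighbourhood of $x_v$. By Proposition 6 there is $N_1$ such that all sections congruent to the $x_v$ modulo $t^{N_1}$ are linked. This set of sections is Galois-stable. It contains $\psi(u)$ for all $u\in K^m$ close, at $\Sigma$, to a suitable $u^0\in K^m$.

Let $I'\to X$ be the finite part of the Stein factorization of $\mathcal I_K\to X$. Then $V\times_XI'$ is irreducible, because $\psi$ is smooth with geometrically irreducible fibres. Spread it out to an irreducible finite cover of an open subset of $B\times\mathbb A^m$.

Fix a two-dimensional $k$-space $H\subset K$ of functions vanishing to high order on $\Sigma$. Cut the cover successively by $u_i=u_i^0+h_i$, with $h_i\in H$ general. At each stage, the linear system spanned by $u_i-u_i^0$ and $H$ has two-dimensional image. So irreducibility is preserved, by Bertini's theorem [J, Theorem 6.3].

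For the resulting $\sigma=\psi(u)$, the generic fibre of $\sigma^*\mathcal I\to U$ is connected. By (6.1), $\sigma^*\mathcal I$ is connected.

### Step 2. An invariant connected component

**Lemma 8.** Let $Y$ be a smooth cubic of dimension $n\geq3$ over $k$, and let $y\in Y$. Every one-pointed genus zero stable map with marked point at $y$ is connected, through such maps, to a bouquet of lines through $y$.

*Proof.* Induct on the degree $e$; the case $e=1$ is trivial. If the domain is reducible, some node separates it into two parts of positive degree. By induction, replace the part not containing the marked point by a bouquet of lines. Slide these lines to the marked point by (6.1). Then apply induction to the other part.

It remains to degenerate a map with irreducible domain and $e\ge2$. Fix a second point $y'\neq y$ of its image. The map moves, with $0\mapsto y$ and $\infty\mapsto y'$, in a family of dimension at least $(n-1)e-n$. This is at least $2$ unless $(n,e)=(3,2)$. Bend-and-break then gives a reducible stable limit, which has two nonconstant components because $y\neq y'$.

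Let $(n,e)=(3,2)$. A double cover of a line degenerates within that line. For smooth conics, consider the pairs $(\ell,\Pi)$ of a line in $Y$ and a plane containing it whose residual conic contains $y$. They form a projective scheme over the connected surface of lines. The fibre over $\ell$ is a point if $y\notin\ell$. If $y\in\ell$, it is the pencil of planes $\ell\subset\Pi\subset T_yY$. So this scheme is connected.

It contains every smooth conic through $y$. It also contains a singular one: take a line through $y$, and a plane containing that line which cuts $Y$ in three lines. Such a plane exists because the discriminant (half-discriminant in characteristic 2) of the residual conic is a quintic form on $\mathbb P^2$. Hence every smooth conic through $y$ degenerates, through such conics, to a singular one. The stable limit is reducible or a double cover of a line. ∎

Write $\sigma'+\mathbf l$ for a section $\sigma'$ with a collection $\mathbf l$ of vertical lines attached. When attaching points coincide we insert contracted components; all ways of doing so are equivalent under $\sim$. By Lemma 8, a stable section with handle $\sigma'$ is equivalent to some $\sigma'+\mathbf l$.

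Apply (6.1) to the parts over $U$ of the total spaces of connected families of stable sections. We obtain:

**(6.2)** *If $f\sim f'$ and a line $\ell$ is attached to $f$, there is a line $\ell'$ attached to the handle of $f'$ with $f+\ell\sim f'+\ell'$.*

By (6.2), the relation "$\sigma'+\mathbf l'\sim\sigma''+\mathbf l''$ for some $\mathbf l',\mathbf l''$" is transitive. An admissible family over a smooth curve becomes, after finite base change, a family of stable maps to $\mathcal X$ with the same handles. No trees appear over $\Sigma$, since the family is regular there. So linked sections satisfy this relation.

For the section $\sigma$ of Step 1, the connected component of $\sigma+\mathbf l$ depends only on the number $e$ of lines, because $\sigma^*\mathcal I$ is connected. The same holds for each of the finitely many conjugates of $\sigma$. They are linked to $\sigma$ and have the same degree. By (6.2), for large $e$ they all give the same connected component $\mathcal N\subset\mathcal M$. Thus $\mathcal N$ is Galois-invariant.

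### Step 3. An invariant irreducible component

Write $T=T_{\mathcal X'/B}$. The stack $\mathfrak M$ of curves obtained from $B$ by attaching rational trees is smooth, and the nodes can be smoothed independently. At a stable section $f$, the obstruction space of $\mathcal M$ is the cokernel of the natural map
$$\partial:T\mathfrak M\to H^1(f^*T).$$

If $\partial$ is surjective, $f$ is a smooth point and lies on a unique irreducible component $\mathcal Z(f)$. Call $f$ *good* if, in addition, the general member of $\mathcal Z(f)$ is a section and these sections dominate $\mathcal X'$. Goodness is an open condition. A *tooth* now means a member of $\mathcal F$ attached by its point $0$ at a smooth point of the domain over $U$.

*Every $f$ becomes good after attaching a suitable finite set $A$ of teeth, and $A$ may avoid any given finite set of points.*

This is the argument of [GHS, §2]. Fix a smooth point $p_0$ of the domain, on the handle over $U$. Attaching teeth does not change $H^1(f^*T(-p_0))$. As in Lemma 1(iii), smoothing the node of a tooth with tangent vector $\xi$ at a point $p$ contributes the class of the principal part $\xi/t_p$. By Serre duality these classes span, since $p$ may be general on any component and $\xi$ may be general.

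Choose two disjoint spanning sets of teeth. Then $\partial$ is surjective, and evaluation at $p_0$ is a submersion to the fibre. Any node can be smoothed to first order, by cancelling its obstruction with a spanning set that does not involve it. So $f+A$ is good.

If $f$ is good, it stays good after attaching any tooth $\delta$. Indeed, $\partial$ remains surjective, and $f+\delta$ deforms to a section with $H^1=0$ carrying a free tooth, which can be smoothed.

Let $\mathcal Z$ be a component containing good points. Let $\mathcal U$ parametrize a good member of $\mathcal Z$ together with a smooth point of its domain over $U$. Then $\mathcal U$ is irreducible and dominates $\mathcal X_U$. By Lemma 7, $\mathcal U\times_{\mathcal X_U}\mathcal F$ is smooth over $\mathcal U$ with irreducible generic fibre, so it is irreducible. It therefore maps into a single component $\theta\mathcal Z$. Thus
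$$\mathcal Z(f+\delta)=\theta\mathcal Z(f)$$
for every good $f$ and every tooth $\delta$. Since $\mathcal F$ is defined over $k_0$, the operation $\theta$ commutes with the Galois action.

For arbitrary $f$, choose $A$ with $f+A$ good, and put
$$\mathcal Z_j(f)=\theta^{\,j-|A|}\mathcal Z(f+A)\qquad(j\ge|A|).$$
If $A'$ is another choice, attached at different points, then
$$\theta^{|A'|}\mathcal Z(f+A)=\mathcal Z(f+A+A')=\theta^{|A|}\mathcal Z(f+A').$$
Any two choices can be compared with a third disjoint from both. So the sequence $\mathcal Z_j(f)$ is independent of $A$, up to finitely many terms.

Teeth deform along with $f$, and goodness is open. Hence the sequence, up to finitely many terms, is locally constant in $f$. It is therefore constant on $\mathcal N$.

Take $f\in\mathcal N$. The pair $(f,A)$ has finitely many conjugates, and the conjugates of $f$ lie in $\mathcal N$. So $\mathcal Z_j(f)$ is Galois-invariant for large $j$. Its open subset of sections descends to a geometrically irreducible $k_0$-variety. This proves Theorem B. ∎

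## 7. Proof of Theorem A

Write $K=\mathbb F_q(B)$ and $K_j=\mathbb F_{q^{2^j}}(B)$. Theorem B and the Lang–Weil estimates give:

**(7.1)** *Given finitely many $x_v\in X(K_v)$ and $N\geq1$, for all large $j$ some point of $X(K_j)$ is congruent to each $x_v$ modulo $t_v^N$ at every place above $v$.*

**Part 1.** Let $y\in X(K_j)$, with conjugate $\bar y$ over $K_{j-1}$. If $y=\bar y$, then $y\in X(K_{j-1})$. Otherwise their line is defined over $K_{j-1}$. Either it lies in $X$, or $y\circ\bar y\in X(K_{j-1})$. In all cases $X(K_{j-1})\ne\emptyset$. Descending induction from (7.1) gives $X(K)\neq\emptyset$.

**Part 3.** Let $x_v$, $v\in\Sigma$, be hyperbolic. By Part 1 and Lemma 3 there is an étale map $\psi_1:V_1\to X$ over $K$. Choose $c\in\psi_1(V_1(K))$ transverse to all $x_v$.

We have $x_v\circ(c\circ x_v)=c$. So Hensel's lemma gives the following for every sufficiently large $N$, uniformly in the finite extension $E/K_v$. If $y,y'\in X(E)$ are congruent to $x_v$ modulo $t_v^N$, then the pairs $(c,y)$ and $(y',c\circ y)$ are transverse, and $y'\circ(c\circ y)\in\psi_1(V_1(E))$. Equivalently,
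$$y'=\psi_1(u)\circ(c\circ y)\quad\text{for some }u\in V_1(E).\tag{7.2}$$

Fix such an $N$. Let $\Omega_j$ be the product of these congruence neighbourhoods over the places of $K_j$ above $\Sigma$. By (7.2) and weak approximation for affine space, if $X(K_j)$ meets $\Omega_j$, then it is dense in $\Omega_j$. We show that in this case $X(K_{j-1})$ meets $\Omega_{j-1}$.

Let $E$ be a completion of $K_{j-1}$ above $v\in\Sigma$, and put $E'=E\otimes_{K_{j-1}}K_j$. We need $y_E\in X(E')$ such that $y_E\circ\bar y_E$ is defined, and such that $y_E$ and $y_E\circ\bar y_E$ are both as close to $x_v$ as we wish. Let $\ell$ be a line showing that $x_v$ is hyperbolic. Take a small $\epsilon\in E'$ with $\epsilon\ne\bar\epsilon$.

*Suppose $\ell\not\subset X$.* Take a smooth analytic arc $y(T)$ in $X$ over $K_v$, with $y(0)=x_v$ and tangent line $\ell$. Put $y_E=y(\epsilon)$. The line through $y_E$ and $\bar y_E$ tends to $\ell$ as $\epsilon\to0$. Since $\ell\cap X=3x_v$, the third point tends to $x_v$.

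*Suppose $\ell\subset X$.* Parametrize $\ell$ as $\mathbf a+T\mathbf b$, with $\mathbf a$ representing $x_v$. The partials of $F$ restrict to binary quadrics on $\ell$ without a common zero, so they generate all binary cubics. Thus $(\mathbf a',\mathbf b')\mapsto F(\mathbf a'+T\mathbf b')$ is a submersion at $(\mathbf a,\mathbf b)$. For small nonzero $\delta\in E$, there is therefore a nearby pair over $E$ with
$$F(\mathbf a'+T\mathbf b')=\delta\,T(T-\epsilon)(T-\bar\epsilon).$$
Take $y_E=\mathbf a'+\epsilon\mathbf b'$. The third point is $\mathbf a'$.

Now approximate all the $y_E$ by one point $y\in X(K_j)$. Then $y\circ\bar y\in X(K_{j-1})\cap\Omega_{j-1}$. By (7.1) and descending induction, $X(K)$ meets $\Omega_0$. Since $N$ can be arbitrarily large, Part 3 follows.

**Part 2.** The lines with contact at least 3 at $x_v$ are the zeros of a quadratic form on the $n$-dimensional tangent space. Over a local field of positive characteristic, every quadratic form in at least five variables has a nontrivial zero. So for $n\ge5$ every local point is hyperbolic, and Part 3 applies. ∎
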